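\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{note}[proposition]{Note}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal{H}}

\title[Random Walk on a Free Burnside Group]{Random Walk on a Free Burnside Group: A Local Limit Theorem without Hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 60B15, secondary 20F50, 60J10, 05C81}
\keywords{free Burnside group, random walk, Green's function, local limit theorem, loop erasure, cogrowth}

\begin{document}

\begin{abstract}
The transition probabilities of simple random walk on a free Burnside group of large odd exponent are shown to be asymptotic to $CR^{-n}n^{-3/2}$. This is deduced from a criterion that applies to arbitrary Cayley graphs and assumes no negative curvature. Suppose that the graph has degree $q+1$ and cogrowth $\alpha$, and that any two vertices are joined by $O(\theta^{n})$ self-avoiding paths of length $n$, where $\theta\geq1$. If $\alpha\theta<q$, then the Green's function decays exponentially at its radius of convergence $R$, it has a square root singularity there, and the local limit theorem holds. The threshold $q$ cannot be raised.
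\end{abstract}

\maketitle

\section{Introduction}

\subsection{Green's function and return probabilities}
Let $\Gamma$ be a group with a finite symmetric generating set $S$, where $1\notin S$ and $|S|=d=q+1\geq3$. Let $X_n$ be simple random walk on the Cayley graph, and let $P$ be its transition operator on $\ell^2(\Gamma)$. The \emph{Green's function}
\[
G_r(x,y)=\sum_{n=0}^\infty P^x\{X_n=y\}r^n
\]
has radius of convergence $R=1/\|P\|$. Kesten \cite{kesten} showed that $\|P\|\geq2\sqrt q/d$, and $R>1$ exactly when $\Gamma$ is nonamenable. The \emph{local limit problem} is to find the subexponential factor by which $P^x\{X_n=y\}$ differs from $R^{-n}$.

On free groups this factor is a multiple of $n^{-3/2}$ \cite{gerl-woess,lalley:free}. Lalley \cite{lalley} proved that on a surface group of large genus the Green's function has a square root singularity at $R$, which points to the same factor. The local limit theorem was then established for symmetric, finitely supported walks on co-compact Fuchsian groups by Gou\"ezel and Lalley \cite{gouezel-lalley}, and on all nonelementary hyperbolic groups by Gou\"ezel \cite{gouezel}. Dussaule \cite{dussaule} extended it to relatively hyperbolic groups under a nondegeneracy hypothesis. Other exponents occur on some free products \cite{cartwright}. The proofs in \cite{lalley,gouezel-lalley,gouezel,dussaule} use hyperbolicity twice, first for Ancona's inequalities at $r=R$ and then for a symbolic coding of the geodesics.

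Neither tool is available on the \emph{free Burnside group}
\[
B(m,N)=\langle a_1,\dots,a_m \mid w^N=1\text{ for every word }w\rangle .
\]
This group has no element of infinite order, so it contains no free subgroup, and none of its elements can act loxodromically on a hyperbolic space. Adian \cite{adian}, answering a question of Kesten, proved that $R>1$ when $m\geq2$ and $N\geq665$ is odd. Our first result determines the subexponential factor.

\begin{theorem}\label{thm:burnside}
Let $m\geq2$ and let $N>10^4$ be odd. For simple random walk on $B(m,N)$ with generators $a_i^{\pm1}$ there are constants $C_{x,y}>0$ such that
\[
P^x\{X_n=y\}\sim C_{x,y}R^{-n}n^{-3/2}\qquad\text{as }n\to\infty .
\]
\end{theorem}

To my knowledge this is the first local limit theorem on a finitely generated infinite torsion group.

\subsection{Sparse Cayley graphs}
Theorem~\ref{thm:burnside} is a special case of a result in which a counting condition takes the place of hyperbolicity. Define the \emph{cogrowth} $\alpha\in[\sqrt q,q]$ by
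\begin{equation}\label{eq:alpha}
\alpha+q/\alpha=d/R .
\end{equation}
For a proper quotient of a free group, $\alpha$ is the exponential growth rate of the number of reduced words that represent the identity (Grigorchuk \cite{grigorchuk}). A path is \emph{self-avoiding} if it visits no vertex twice.

\begin{definition}\label{def:sparse}
A Cayley graph is \emph{sparse} if there are constants $C<\infty$ and $\theta\geq1$ with
\begin{equation}\label{eq:sparse}
\alpha\theta<q
\end{equation}
such that, for all $x,y\in\Gamma$ and $n\geq0$, at most $C\theta^n$ self-avoiding paths of length $n$ lead from $x$ to $y$.
\end{definition}

A sparse graph has $\alpha<q$, and hence $R>1$. Call a function $h$ \emph{$R$-harmonic} if $h=RPh$.

\begin{theorem}\label{thm:green}
For simple random walk on a sparse Cayley graph:
\begin{enumerate}
\item[(A)] $G_R(1,x)$ decays exponentially in the word length $|x|$;
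\item[(B)] $\sum_xG_R(1,x)^2=\infty$;
\item[(C)] there are a constant $0<c<\infty$ and a positive $R$-harmonic function $\varphi$ with $\varphi(1)=1$ such that, as $r\uparrow R$,
\[
G_R(x,y)-G_r(x,y)\sim\varphi(x^{-1}y)\sqrt{\frac{R-r}{cR}} .
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:llt}
On a sparse Cayley graph that is not bipartite,
\begin{equation}\label{eq:llt}
P^x\{X_n=y\}\sim\frac{\varphi(x^{-1}y)}{\sqrt{4\pi c}}\,R^{-n}n^{-3/2}.
\end{equation}
On a sparse bipartite Cayley graph the same holds along $n\equiv|x^{-1}y|\pmod2$, with the right side doubled.
\end{theorem}

\begin{note}\label{note:sharp}
Condition \eqref{eq:sparse} is sharp. For every $\delta>0$ and every odd $q\geq3$ there is a Cayley graph with $\alpha\theta<(1+\delta)q$ on which the $n^{-3/2}$ law fails; see section~\ref{ssec:sharp}.
\end{note}

\subsection{Dehn presentations}
Sparseness can be read off from a presentation. Consider generators $a_1,\dots,a_m$, with $m\geq2$ and $q=2m-1$, and a finite or infinite set of cyclically reduced relators. Call a word \emph{trivial} if it represents the identity.

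\begin{definition}
The presentation is a \emph{Dehn presentation with parameters} $(\ell,\beta,\gamma)$ if the following hold.
\begin{enumerate}
\item[(D1)] Every relator has length at least $\ell$.
\item[(D2)] For each $s$ there are at most $q^{\beta s}$ relators of length $s$.
\item[(D3)] Every nonempty, cyclically reduced, trivial word has a cyclic permutation containing a subword $E$ with the following property. For some word $D$, the word $ED^{-1}$ is a cyclic permutation of a relator or of its inverse, and $|E|-|D|\geq\gamma(|E|+|D|)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:dehn}
The Cayley graph of a Dehn presentation is sparse whenever $\ell\geq10^4$, $\gamma\geq1/3$ and $\beta/\gamma\leq1/8$.
\end{theorem}

These parameters were introduced by Adian. His proof that $B(m,N)$ is nonamenable rests on the following consequence of the Novikov--Adian theory, which is the only fact about Burnside groups used in this paper.

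\begin{theorem}[Adian \cite{adian}]\label{thm:adian}
For $m\geq2$ and odd $N\geq665$, the group $B(m,N)$ has a Dehn presentation on the generators $a_1,\dots,a_m$ with $\ell=N$, $\beta=1/45$ and $\gamma=1/3$.
\end{theorem}

Here $\beta/\gamma=1/15$. The relation $a_1^N=1$ has odd length, so the Cayley graph is not bipartite. Thus Theorem~\ref{thm:burnside} follows from Theorems~\ref{thm:llt}, \ref{thm:dehn} and \ref{thm:adian}.

\begin{note}
Theorem~\ref{thm:dehn} also covers every $C'(1/15)$ small cancellation presentation, finite or infinite, whose relators have length at least $10^4$. Greendlinger's lemma \cite[ch.~V]{lyndon-schupp} gives $\gamma=3/5$. A relator of length $s$ is determined by its first $\lceil s/15\rceil$ letters, so one may take $\beta=1/14$. In particular, the surface groups of large genus studied in \cite{lalley} are sparse.
\end{note}

\subsection{The critical exponent}
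Set
\[
\eta(r)=\sum_xG_r(1,x)^2,\qquad \tau(r)=\sum_{x,y}G_r(1,x)G_r(x,y)G_r(y,1).
\]
Since $G_r$ is the kernel of $(I-rP)^{-1}$, for $r<R$ we have
\begin{equation}\label{eq:ode}
\frac{d}{dr}\bigl(rG_r(x,y)\bigr)=\sum_vG_r(x,v)G_r(v,y),\qquad \frac{d}{dr}\bigl(r^2\eta\bigr)=2r\tau .
\end{equation}
We follow Lalley \cite{lalley} in deducing the exponent $1/2$ from a relation $\tau\sim c\eta^3$. The new ingredient is the proof of this relation, which uses loop-erased paths in place of geodesics. The weights of loop-erased paths are submultiplicative on every graph, and this substitutes for Ancona's inequality. Each step of such a path costs a factor of at most $\alpha/q$, so condition \eqref{eq:sparse} makes long cycles negligible.

The estimates are proved in sections~\ref{sec:prelim}--\ref{sec:apriori}. Section~\ref{sec:div} shows that $\eta(R)=\infty$, and section~\ref{sec:ratio} deduces from this a ratio limit theorem. Section~\ref{sec:exponent} completes the proofs of Theorems~\ref{thm:green} and \ref{thm:llt}, and section~\ref{sec:dehn} proves Theorem~\ref{thm:dehn}.

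\begin{note}
Sparseness depends on the generating set. The method says nothing about general step distributions on $B(m,N)$, and it does not identify the Martin boundary.
\end{note}

\subsection{Standing conventions}
Unless stated otherwise, $1\leq r<R$ and $z=r/d$. The argument $r$ is often omitted. Constants $C,C_j,\dots$ never depend on $r$, but may differ from one occurrence to the next. The norm $\|\cdot\|$ is that of $\ell^2(\Gamma)$, and $B_j$ is the ball of radius $j$ about $1$. We put
\[
u=\alpha/q,\qquad\kappa=u\theta .
\]
In sections~\ref{sec:prelim}--\ref{sec:exponent} the graph is assumed sparse, so that $\kappa<1$, except where a statement says otherwise.

\section{Green's function: preliminaries}\label{sec:prelim}

\subsection{Sums over paths}
Give a path of length $n$ the weight $z^n$. Then $G(x,y)$ is the total weight of the paths from $x$ to $y$. It is symmetric, it is invariant under left translation, and it satisfies the Harnack inequality
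\begin{equation}\label{eq:harnack}
G(x,ys)\geq G(x,y)/d\qquad(s\in S).
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cs}
\sum_aG(x,a)G(a,y)\leq\eta\qquad\text{for all }x,y.
\end{equation}

For a finite set $A$, let $G^A(x,y)$ be the total weight of the paths from $x$ to $y$ that have no vertex in $A$. For $v\in A$, let $F^A(x,v)$ be the total weight of the paths from $x$ to $v$ that meet $A$ only at their last vertex. Splitting a path at its first visit to $A$ gives
\begin{equation}\label{eq:killed}
G^A(x,y)=G(x,y)-\sum_{v\in A}F^A(x,v)G(v,y).
\end{equation}

\subsection{Loop erasure}
The facts in this subsection are standard; see \cite[ch.~9]{lawler-limic}. Let $\omega=(\omega_0,\dots,\omega_k)$ be a self-avoiding path. Write $|\omega|=k$ and $\omega_{<i}=\{\omega_0,\dots,\omega_{i-1}\}$. A path has chronological loop erasure $\omega$ if and only if it is obtained by inserting, at each $\omega_i$, a closed path that avoids $\omega_{<i}$. These closed paths are uniquely determined. So the total weight of the paths with loop erasure $\omega$ is
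\begin{equation}\label{eq:W}
W(\omega)=z^k\prod_{i=0}^kG^{\omega_{<i}}(\omega_i,\omega_i),
\qquad\text{and}\qquad G(x,y)=\sum_{\omega:x\to y}W(\omega).
\end{equation}
Here and below, the letters $\omega,\sigma,\xi$ denote self-avoiding paths.

The factors of the product in \eqref{eq:W} are the pivots in Gaussian elimination for the matrix $(G(\omega_i,\omega_j))$. Their product is its determinant, so $W$ is unchanged when $\omega$ is reversed.

Suppose that $\sigma$ ends at $v$, and let $A$ be the set of its other vertices. Applying \eqref{eq:W} in the complement of $A$ gives
\begin{equation}\label{eq:continue}
\sum_{\substack{\omega\text{ begins with }\sigma\\ \omega\text{ ends at }b}}W(\omega)=W(\sigma)\,\frac{G^A(v,b)}{G^A(v,v)} .
\end{equation}

\section{A priori estimates}\label{sec:apriori}

\subsection{The cost of a step}
The first lemma refines the renewal and retracing inequalities of \cite[\S\S2--3]{lalley}. It needs no symmetry among the generators.

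\begin{lemma}\label{lem:step}
On any Cayley graph with $\alpha<q$ we have $G_R(1,1)<\infty$, and
\[
zG_r^{\{1\}}(s,s)\leq u\qquad\text{for all }s\in S\text{ and }r\leq R .
\]
\end{lemma}

\begin{proof}
Let $r<R$, and put $g=zG(1,1)$ and $F_s=G(s,1)/G(1,1)=F^{\{1\}}(s,1)$. By \eqref{eq:killed},
\[
zG^{\{1\}}(s,s)=g(1-F_s^2).
\]
The left side is at most $F_s$, because it is the weight of those first-passage paths from $s$ to $1$ whose last step starts at $s$. Let $f\in(0,1)$ solve $g(1-f^2)=f$. The function $t\mapsto g(1-t^2)-t$ is decreasing for $t>0$, so $F_s\geq f$. Therefore
\[
zG^{\{1\}}(s,s)\leq g(1-f^2)=f .
\]
The identity $G(1,1)=1+z\sum_sG(s,1)$ gives
\[
\frac dr=\frac1g+\sum_sF_s\geq\frac{1-f^2}{f}+df=\frac1f+qf .
\]
As $r\uparrow R$, the number $f$ increases to a limit $f_R$ with $1/f_R+qf_R\leq\alpha+q/\alpha$. This forces $1/\alpha\leq f_R\leq\alpha/q$. Hence $f\leq u<1$ for all $r<R$, and $g=f/(1-f^2)$ is bounded. The case $r=R$ follows by monotone convergence.
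\end{proof}

Consequently $G_r(x,y)$, $G_r^A(x,y)$ and $F^A_r(x,v)$ are finite and continuous on $[1,R]$. In \eqref{eq:W}, each factor with $i\geq1$ is at most $u/z$. Moreover $G^A$ decreases as $A$ grows, and $G(1,1)\geq1$. So for any self-avoiding concatenation,
\begin{equation}\label{eq:submult}
W(\sigma\omega)\leq u^{|\sigma|}W(\omega),\qquad
W(\omega\sigma\omega')\leq W(\omega)\,u^{|\sigma|}\,W(\omega').
\end{equation}

\subsection{Exponential decay}
By \eqref{eq:W}, \eqref{eq:submult} and Definition~\ref{def:sparse}, for all $r\leq R$,
\begin{equation}\label{eq:decay}
G_r(1,x)\leq C\sum_{n\geq|x|}\theta^nu^n\leq C\kappa^{|x|}.
\end{equation}
This proves Theorem~\ref{thm:green}(A).

\subsection{Pairs of paths}
The next estimate is analogous to the bubble condition for self-avoiding walk \cite{madras-slade}. For $j\geq0$, let $T_j$ be the sum of $W(\omega)W(\omega')$ over all pairs such that $\omega$ passes through $1$, the path $\omega'$ avoids $B_j$, and the two paths have the same initial point and the same terminal point. These endpoints range over all of $\Gamma$.

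\begin{lemma}\label{lem:pairs}
There are finite constants $\varepsilon_j\to0$, independent of $r$, such that $T_j\leq\varepsilon_j\eta^2$.
\end{lemma}

\begin{proof}
Let the two paths run from $a$ to $b$. Follow $\omega$ backward and forward from $1$ until it first meets $\omega'$, at $y$ and $y'$ respectively. Let $\sigma$ and $\sigma'$ be the parts of $\omega$ and $\omega'$ between $y$ and $y'$. Together they form a simple cycle through $1$, of some length $n>2j$.

Orient this cycle along $\sigma$, start it at $1$, and delete its last edge. What remains is a self-avoiding path from $1$ to a neighbor of $1$. There are thus at most $C\theta^n$ possible cycles, and at most $Cn^2\theta^n$ possibilities for $(\sigma,\sigma')$.

Fix one of these and sum over the four remaining pieces of $\omega$ and $\omega'$. The path $\omega'$ may visit $y$ and $y'$ in either order. By \eqref{eq:submult} and \eqref{eq:cs}, the sum is at most
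\[
u^n\sum_{a,b}G(a,y)G(y',b)\bigl[G(a,y)G(y',b)+G(a,y')G(y,b)\bigr]\leq2u^n\eta^2 .
\]
So we may take $\varepsilon_j=C\sum_{n>2j}n^2\kappa^n$.
\end{proof}

\subsection{A random self-avoiding path}
For a self-avoiding path $\xi$ that starts at $1$ and ends at $a=a(\xi)$, put
\[
\pi_r(\xi)=W(\xi)G(1,a)/\eta .
\]
By \eqref{eq:W} this is a probability distribution. Write $E_r$ for the corresponding expectation, and set
\[
\Delta_k(\xi)=\sum_{k<i\leq|\xi|}G(1,\xi_i).
\]

\begin{lemma}\label{lem:escape}
$\lim_{k\to\infty}\sup_rE_r\Delta_k=0$.
\end{lemma}

\begin{proof}
Let $\sigma$ have length $i$ and run from $1$ to $v$. By \eqref{eq:submult} and \eqref{eq:cs}, the probability that $\xi$ begins with $\sigma$ is at most
\[
u^i\sum_aG(v,a)G(1,a)/\eta\leq u^i .
\]
Hence $\pi_r\{|\xi|\geq i,\ \xi_i=v\}\leq C\kappa^i$ for every $v$. Choose $\delta>0$ with $d^\delta\kappa<1$. Use this bound for $|v|\leq\delta i$, and \eqref{eq:decay} for $|v|>\delta i$. This gives
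\[
E_r\bigl[G(1,\xi_i);\,|\xi|\geq i\bigr]\leq C(d^\delta\kappa)^i+C\kappa^{\delta i},
\]
which is summable in $i$.
\end{proof}

\section{Divergence at $r=R$}\label{sec:div}

\begin{proposition}\label{prop:div}
$\eta(r)\to\infty$ as $r\uparrow R$.
\end{proposition}

This is Theorem~\ref{thm:green}(B). The proof uses a continued fraction indexed by self-avoiding paths, of the kind found in \cite{giscard}.

\begin{proof}
For a self-avoiding path $\omega$ of length $k\geq0$ starting at $1$, put
\[
U(\omega)=zG^{\omega_{<k}}(\omega_k,\omega_k).
\]
Then $U(\omega)\geq z$, and $U(\omega)\leq u$ if $k\geq1$. Let $\mathcal C(\omega)$ be the set of paths $\sigma$ of length at least $1$, from $\omega_k$ to a neighbor of $\omega_k$, such that $\omega\sigma$ is self-avoiding. It has at most $C\theta^n$ elements of length $n$. Write $\sigma^i$ for the first $i$ steps of $\sigma$.

Consider the paths that leave $\omega_k$, avoid $\omega_{<k}$, and return to $\omega_k$ only at their last step. Remove the first and last steps and apply \eqref{eq:W} in the complement of $\omega$. This shows that their total weight is $z\sum_{\sigma}\prod_iU(\omega\sigma^i)$. Summing over the number of returns, we obtain, with $t=1/z$,
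\begin{equation}\label{eq:fraction}
\frac1{U(\omega)}+\sum_{\sigma\in\mathcal C(\omega)}\prod_{i=1}^{|\sigma|}U(\omega\sigma^i)=t .
\end{equation}

Suppose that $\eta(R)<\infty$. By the analogue of \eqref{eq:ode} for $G^A$,
\[
\psi(\omega):=-\frac{\partial}{\partial t}\log U(\omega)
=z\,\frac{\|G^{\omega_{<k}}(\omega_k,\cdot)\|^2}{G^{\omega_{<k}}(\omega_k,\omega_k)}\leq z\,\eta(R).
\]
Differentiating \eqref{eq:fraction} in $t$ gives
\begin{equation}\label{eq:linear}
\frac{\psi(\omega)}{U(\omega)}-\sum_{\sigma\in\mathcal C(\omega)}\Bigl(\prod_iU(\omega\sigma^i)\Bigr)\sum_i\psi(\omega\sigma^i)=1 .
\end{equation}
Since $\psi$ is bounded and $\kappa<1$, both \eqref{eq:fraction} and \eqref{eq:linear} extend to $r=R$ by dominated convergence.

Now take $r=R$, and put $\widetilde U=Ue^{\delta\psi}$ with $\delta>0$ small. By Taylor's formula and the two identities,
\[
\frac1{\widetilde U(\omega)}+\sum_{\sigma\in\mathcal C(\omega)}\prod_i\widetilde U(\omega\sigma^i)=t-\delta+O(\delta^2).
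\]
The error is at most $C\delta^2\bigl(1+\sum_nn^2\kappa^ne^{C\delta n}\bigr)$, so it is uniform in $\omega$. Fix $\delta$ so that the left side is at most $t'=t-\delta/2$ for all $\omega$.

Let $\Lambda$ be a finite set containing $1$. For $\omega\subset\Lambda$ define $U'(\omega)\in(0,\infty]$ in the same way as $U(\omega)$, but with $z'=1/t'$ and with all paths confined to $\Lambda$. We claim that $U'\leq\widetilde U$, and argue by downward induction on $|\omega|$. If the claim holds for all proper extensions of $\omega$ in $\Lambda$, then
\[
\Sigma:=\sum_{\sigma\in\mathcal C(\omega),\ \sigma\subset\Lambda}\ \prod_iU'(\omega\sigma^i)\leq t'-1/\widetilde U(\omega)<t'.
\]
The series over the number of returns therefore converges, and $U'(\omega)=1/(t'-\Sigma)\leq\widetilde U(\omega)$. This proves the claim.

Take $\omega=(1)$ and let $\Lambda$ increase to $\Gamma$. We get $G_{r'}(1,1)<\infty$ for $r'=d/t'>R$, which contradicts the definition of $R$.
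\end{proof}

\section{Conformal measures and a ratio limit theorem}\label{sec:ratio}

This section uses only that $\alpha<q$ and that $\eta(r)\to\infty$. Its purpose is to prove the convergence of
\[
\varphi_r(y)=\frac1\eta\sum_aG(1,a)G(a,y).
\]
The argument is modeled on the uniqueness of conformal densities for Kleinian groups of divergence type \cite{sullivan}.

\subsection{Conformal measures}
Let $\cH$ be the set of positive functions $h$ on $\Gamma$ such that $h(1)=1$ and $h(xs)\geq h(x)/d$ for all $x\in\Gamma$ and $s\in S$. It is compact and metrizable under pointwise convergence. Define $h^x\in\cH$ by $h^x(y)=h(xy)/h(x)$, so that $(h^x)^y=h^{xy}$. Let $\cH_R$ be the set of $R$-harmonic elements of $\cH$.

A probability measure $\nu$ on $\cH$ is \emph{conformal} if
\begin{equation}\label{eq:conformal}
\int h(y)^2\,\Phi(h^y)\,d\nu(h)=\int\Phi\,d\nu
\end{equation}
for all $y\in\Gamma$ and all continuous $\Phi$. The identity then holds for all nonnegative Borel $\Phi$.

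Let $k_r=G(1,\cdot)/G(1,1)\in\cH$. Let $\nu_r$ be the distribution of $k_r^x$ when $x$ is chosen with probability $G(1,x)^2/\eta$. The substitution $x\mapsto xy$ shows that $\nu_r$ is conformal. Also $\varphi_r(y)=\int h(y)\,d\nu_r$.

\begin{proposition}\label{prop:ratio}
On any Cayley graph with $\alpha<q$ and $\eta(r)\to\infty$, there is exactly one conformal measure $\nu$ carried by $\cH_R$, and $\nu_r\to\nu$ weakly as $r\uparrow R$. In particular, $\varphi_r$ converges pointwise to the positive $R$-harmonic function $\varphi=\int h\,d\nu$.
\end{proposition}

\subsection{Two lemmas}
For $h\in\cH_R$ set
\[
I_r(h)=\frac1\eta\sum_xG(1,x)^2h(x)^2 .
\]

\begin{lemma}\label{lem:density}
If $\nu$ is conformal and carried by $\cH_R$, then for every continuous $\Phi$,
\[
\int\Phi\,d\nu_r-\int\Phi\,I_r\,d\nu\longrightarrow0\qquad\text{as }r\uparrow R .
\]
\end{lemma}

\begin{proof}
For $h\in\cH_R$ and real $f\in\ell^2(\Gamma)$, expanding the square gives
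\begin{equation}\label{eq:ground}
\langle f,(I\mp RP)f\rangle=\frac R{2d}\sum_{x\in\Gamma,\,s\in S}h(x)h(xs)\Bigl(\frac{f(x)}{h(x)}\mp\frac{f(xs)}{h(xs)}\Bigr)^2 .
\end{equation}
Take the upper sign and $f=G(1,\cdot)$. Since $I-RP=(R/r)(I-rP)-(R/r-1)I$, the left side is at most $RG_R(1,1)$. The $(x,s)$ term of the sum is at least $f(x)^2|h^x(s)-k_r^x(s)|^2/d$. Hence, for $y\in S$,
\[
\sum_xG(1,x)^2\,|h^x(y)-k_r^x(y)|^2\leq C_y ,
\]
uniformly in $r$ and $h$. This extends to all $y\in\Gamma$ by induction on $|y|$, using $h^x(ys)=h^x(y)h^{xy}(s)$ and \eqref{eq:harnack}.

Now $\eta\to\infty$ and $\Phi$ is uniformly continuous. It follows that
\[
\int\Phi\,d\nu_r-\frac1\eta\sum_xG(1,x)^2\Phi(h^x)\longrightarrow0
\]
uniformly in $h\in\cH_R$. Integrate against $\nu$. By \eqref{eq:conformal}, $\int\Phi(h^x)\,d\nu=\int h(x^{-1})^2\Phi(h)\,d\nu$. Since $G(1,x)=G(1,x^{-1})$, the lemma follows.
\end{proof}

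\begin{lemma}\label{lem:moment}
If $\nu$ is conformal and carried by $\cH_R$, then $\int I_r^2\,d\nu\leq4$.
\end{lemma}

\begin{proof}
This is the second moment estimate for intersections of Markov chains \cite{lps}. Fix $h\in\cH_R$. Let $Z_n$ be the chain that starts at $1$ and steps from $x$ to $xs$ with probability $Rh(xs)/(d\,h(x))$. Put $L(x)=\sum_n(r/R)^n\mathbf 1\{Z_n=x\}$. Then $EL(x)=G(1,x)h(x)$, and the Markov property gives
\[
EL(x)L(y)\leq G(1,x)G(x,y)h(y)+G(1,y)G(y,x)h(x).
\]
Let $L'$ be an independent copy of $L$, and put $J=\sum_xL(x)L'(x)$. Then $EJ=\eta I_r(h)$, so
\[
\eta^2I_r(h)^2\leq EJ^2=\sum_{x,y}\bigl(EL(x)L(y)\bigr)^2\leq4\sum_{x,y}G(1,x)^2G(x,y)^2h(y)^2 .
\]
Since $\int h(y)^2\,d\nu=1$, the right side has integral $4\eta^2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:ratio}}
Let $\nu'$ be a weak limit point of $\nu_r$ as $r\uparrow R$. It is conformal. The function $h=k_r^x$ satisfies $h(y)=rPh(y)$ unless $xy=1$, and for fixed $y$ this event has probability $O(1/\eta)$. So $\nu'$ is carried by $\cH_R$.

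Let $\nu$ be any conformal measure carried by $\cH_R$. The two lemmas give $|\int\Phi\,d\nu'|\leq2\|\Phi\|_{L^2(\nu)}$ for continuous $\Phi$, and hence $\nu'\ll\nu$. Both measures satisfy \eqref{eq:conformal}, so the density $d\nu'/d\nu$ is almost everywhere invariant under the maps $h\mapsto h^y$.

If this density were not constant, there would be an invariant set $A$ with $0<\nu(A)<1$. The normalized restrictions of $\nu$ to $A$ and to its complement would both be conformal. Then $\nu'$ would be absolutely continuous with respect to each of them, which is impossible. Hence $\nu'=\nu$. This proves both uniqueness and convergence. \qed

\section{Critical exponent and local limit theorem}\label{sec:exponent}

\subsection{A formula for $\tau$}
For a self-avoiding path $\xi$ starting at $1$, let
\[
g_\xi(b)=G^{\xi\setminus\{1\}}(1,b).
\]
Thus $0\leq g_\xi\leq G(1,\cdot)$ and $g_\xi(1)\geq1$.

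\begin{lemma}
With $a=a(\xi)$,
\begin{equation}\label{eq:tau}
\tau=\sum_\xi W(\xi)\,\frac{\|g_\xi\|^2}{g_\xi(1)^2}\sum_bG(a,b)\,g_\xi(b).
\end{equation}
\end{lemma}

\begin{proof}
The sum $\sum_yG(1,y)G(y,x)$ counts each path from $1$ to $x$ with multiplicity one more than its length. In the decomposition that leads to \eqref{eq:W}, this multiplicity is $\sum_i(n_i+1)$, where $n_i$ is the length of the closed path inserted at $\omega_i$. The closed paths at $v$ that avoid $A$, counted with multiplicity one more than their length, have total weight $\|G^A(v,\cdot)\|^2$. Hence
\[
\tau=\sum_xG(1,x)\sum_{\omega:1\to x}W(\omega)\sum_{i=0}^{|\omega|}\frac{\|G^{\omega_{<i}}(\omega_i,\cdot)\|^2}{G^{\omega_{<i}}(\omega_i,\omega_i)} .
\]
Translate each pair $(\omega,i)$ so that $\omega_i=1$. The translated path runs from some point $a$ to some point $b$, and it begins with the reversal of a path $\xi$ from $1$ to $a$. The last fraction becomes $\|g_\xi\|^2/g_\xi(1)$. By \eqref{eq:continue} and the invariance of $W$ under reversal, the paths $\omega$ with given $\xi$ and $b$ have total weight $W(\xi)g_\xi(b)/g_\xi(1)$.
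\end{proof}

\subsection{Convergence of $\tau/\eta^3$}

\begin{proposition}\label{prop:limit}
The limit $c=\lim_{r\uparrow R}\tau/\eta^3$ exists and is finite.
\end{proposition}

\begin{proof}
We make two approximations in \eqref{eq:tau}, each uniform in $r$. What remains is a polynomial in finitely many values of $\varphi_r$.

\emph{Step 1: paths from $a$ to $b$ pass near $1$.} Let $H_j(a,b)$ be the total weight of the paths from $a$ to $b$ that visit $B_j$. Let $\tau_j$ be the sum \eqref{eq:tau} with $H_j(a,b)$ in place of $G(a,b)$. If a path avoids $B_j$, so does its loop erasure. Using $\|g_\xi\|^2/g_\xi(1)\leq\eta$, the last sentence of the preceding proof, and Lemma~\ref{lem:pairs}, we get
\begin{equation}\label{eq:step1}
0\leq\tau-\tau_j\leq\eta T_j\leq\varepsilon_j\eta^3 .
\end{equation}
It therefore suffices to show that $\tau_j/\eta^3$ has a finite limit for each $j$.

\emph{Step 2: only the beginning of $\xi$ matters.} We have $\tau_j/\eta^3=E_rY(a,g_\xi)$, where
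\[
Y(a,g)=\frac{\|g\|^2}{\eta\,g(1)^2}\cdot\frac{\sum_bH_j(a,b)g(b)}{\eta\,G(1,a)} .
\]
By \eqref{eq:harnack}, $H_j(a,b)\leq\sum_{y\in B_j}G(a,y)G(y,b)\leq C_jG(1,a)G(1,b)$. So on functions with $0\leq g\leq G(1,\cdot)$ and $g(1)\geq1$ we have $0\leq Y\leq C_j$ and
\[
|Y(a,g)-Y(a,g')|\leq C_j\bigl(|g(1)-g'(1)|+\eta^{-1/2}\|g-g'\|\bigr).
\]
Suppose that $|\xi|\geq k$, and let $\xi^k$ denote its first $k$ steps. A path counted by $g_{\xi^k}$ but not by $g_\xi$ visits some $\xi_i$ with $i>k$. Thus
\[
0\leq g_{\xi^k}(b)-g_\xi(b)\leq\sum_{i>k}G(1,\xi_i)G(\xi_i,b).
\]
It follows that $|Y(a,g_\xi)-Y(a,g_{\xi^k})|\leq C_j\Delta_k(\xi)$. Also $\pi_r\{|\xi|<k\}\leq C_k/\eta\to0$. In view of Lemma~\ref{lem:escape}, it suffices to show that
\begin{equation}\label{eq:step2}
E_r\bigl[Y(a,g_{\xi^k});\,|\xi|\geq k\bigr]
\end{equation}
converges as $r\uparrow R$, for each $j$ and $k$.

\emph{Step 3: reduction to $\varphi_r$.} By \eqref{eq:continue}, the quantity \eqref{eq:step2} equals
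\begin{equation}\label{eq:step3}
\frac1{\eta^3}\sum_{|\sigma|=k}\frac{W(\sigma)}{g_\sigma(1)^2\,G^{\sigma_{<k}}(\sigma_k,\sigma_k)}
\sum_{a,b,b'}G^{\sigma_{<k}}(\sigma_k,a)\,H_j(a,b)\,g_\sigma(b)\,g_\sigma(b')^2 ,
\end{equation}
where $\sigma$ ranges over the finitely many self-avoiding paths of length $k$ from $1$.

By \eqref{eq:killed}, the functions $G^{\sigma_{<k}}(\sigma_k,\cdot)$ and $g_\sigma$ are finite linear combinations of functions $G(y,\cdot)$, with coefficients that are continuous on $[1,R]$. Next, $H_j(a,b)=\sum_{y\in B_j}F^{B_j}(a,y)G(y,b)$, and $H_j(a,b)=G(a,b)$ when $b\in B_j$. Solving for $F^{B_j}$ gives
\[
H_j(a,b)=\sum_{y,y'\in B_j}G(a,y)\,Q_r(y,y')\,G(y',b),
\]
where $Q_r$ is the inverse of the matrix $(G(y,y'))_{y,y'\in B_j}$. Since $(I-rP)^{-1}\geq\frac12I$ for $r<R$, the inverse $Q_r$ is also continuous on $[1,R]$.

Make these substitutions in \eqref{eq:step3}. In each resulting term, each of the variables $a,b,b'$ occurs in exactly two factors $G$. So \eqref{eq:step3} is a finite linear combination of products $\varphi_r(x_1)\varphi_r(x_2)\varphi_r(x_3)$, with coefficients continuous on $[1,R]$. It converges by Propositions~\ref{prop:div} and \ref{prop:ratio}.
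\end{proof}

\subsection{Positivity of the limit}

\begin{proposition}\label{prop:positive}
$c>0$.
\end{proposition}

\begin{proof}
Put $M(\xi)=\eta^{-1/2}\|g_\xi\|\in[0,1]$. Counting only the paths through $1$ gives
\[
G(a,b)\geq G(1,a)G(1,b)/G(1,1)\geq G(1,a)g_\xi(b)/G(1,1).
\]
So by \eqref{eq:tau} and Jensen's inequality,
\[
\tau/\eta^3\geq G_R(1,1)^{-3}E_rM^4\geq G_R(1,1)^{-3}(E_rM)^4 .
\]
It remains to bound $E_rM$ from below.

For $i\leq|\xi|$, let $\xi^{(i)}$ be the part of $\xi$ from $\xi_i$ onward, translated so as to start at $1$. Split a path from $1$ to $b$ at its last visit to $\xi$. This gives
\[
G(1,b)\leq\sum_{i=0}^{|\xi|}G(1,\xi_i)\,g_{\xi^{(i)}}(\xi_i^{-1}b).
\]
Take $\ell^2$ norms in $b$ and divide by $\eta^{1/2}$. For every $k$ we obtain
\begin{equation}\label{eq:lastexit}
1\leq G_R(1,1)\sum_{i\leq\min(k,|\xi|)}M(\xi^{(i)})+\Delta_k(\xi).
\end{equation}
There are at most $d^i$ choices for the first $i$ steps of $\xi$. So \eqref{eq:submult} and \eqref{eq:harnack} show that $\pi_r\{|\xi|\geq i,\ \xi^{(i)}=\omega\}\leq d^{2i}\pi_r(\omega)$ for every $\omega$. By Lemma~\ref{lem:escape} we can fix $k$ so that $E_r\Delta_k\leq1/2$ for all $r$. Taking expectations in \eqref{eq:lastexit} then gives $1/2\leq C_kE_rM$.
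\end{proof}

\subsection{Proof of Theorem~\ref{thm:green}(C)}
By \eqref{eq:ode} and Proposition~\ref{prop:limit},
\[
\frac d{dr}(r^2\eta)^{-2}=-\frac{4\tau}{r^5\eta^3}\longrightarrow-\frac{4c}{R^5}.
\]
Moreover $(r^2\eta)^{-2}\to0$ by Proposition~\ref{prop:div}, and $c>0$. Integrating from $r$ to $R$ gives
\begin{equation}\label{eq:eta}
\eta(r)\sim(4c)^{-1/2}(1-r/R)^{-1/2}.
\end{equation}
By \eqref{eq:ode} and Proposition~\ref{prop:ratio}, the derivative of $rG_r(x,y)$ is asymptotic to $\varphi(x^{-1}y)\eta(r)$. A second integration proves (C). \qed

\subsection{Proof of Theorem~\ref{thm:llt}}
The passage to the coefficients is the spectral argument of Gou\"ezel and Lalley \cite{gouezel-lalley}, which we recall. Let $f=\delta_x+\delta_y$, let $\mu_f$ be its spectral measure for $P$, and put
\[
b_n=\int_{(0,1/R]}(R\lambda)^n\,d\mu_f(\lambda).
\]
This sequence is nonincreasing. The spectrum in $(-\infty,0]$ makes a bounded contribution to $\langle f,(I-rP)^{-2}f\rangle$. So by \eqref{eq:eta},
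\[
\sum_n(n+1)b_n(r/R)^n=2\eta\bigl(1+\varphi_r(x^{-1}y)\bigr)+O(1)\sim A(1-r/R)^{-1/2},
\]
where $A=2(1+\varphi(x^{-1}y))(4c)^{-1/2}$. Karamata's Tauberian theorem gives $\sum_{k\leq n}(k+1)b_k\sim2A\sqrt{n/\pi}$. By monotonicity, $b_n\sim A\pi^{-1/2}n^{-3/2}$.

Apply this to the pairs $(x,y)$, $(x,x)$ and $(y,y)$, and polarize. It follows that the positive spectrum contributes the right side of \eqref{eq:llt}, asymptotically, to $\langle\delta_x,P^n\delta_y\rangle$.

If the graph is bipartite, multiplication by $(-1)^{|x|}$ conjugates $P$ to $-P$. The negative spectrum then contributes $(-1)^{n+|x^{-1}y|}$ times as much as the positive spectrum.

If the graph is not bipartite, fix a closed path $1=v_0,v_1,\dots,v_l=1$ of odd length, and a function $h\in\cH_R$. For any real $f\in\ell^2(\Gamma)$, the number $2f(x)/h(x)$ is an alternating sum of the $l$ numbers $(f/h)(xv_i)+(f/h)(xv_{i+1})$. The ratios $h(xv_i)/h(x)$ are bounded above and below. So \eqref{eq:ground}, with the lower sign, gives $\|f\|^2\leq C\langle f,(I+RP)f\rangle$. Thus $-1/R$ is not in the spectrum of $P$, and the negative spectrum contributes an amount exponentially smaller than $R^{-n}$. \qed

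\section{Counting paths in a Dehn presentation}\label{sec:dehn}

\subsection{Records of Dehn's algorithm}
Adian \cite{adian} bounded the cogrowth of a Dehn presentation by counting the possible runs of Dehn's algorithm. We use a version of that count. The additional point is that two letters of a self-avoiding path can never cancel each other. Put
\[
\varepsilon(\ell)=\frac{12+18\log\ell+3\log(2\ell)}{\ell}.
\]

\begin{proposition}\label{prop:count}
Consider a Dehn presentation with parameters $(\ell,\beta,\gamma)$, where $\ell\geq4$ and $\gamma\geq1/3$. Let $\lambda=e^{\varepsilon(\ell)}q^{\beta/\gamma}$. Then $\alpha\leq\lambda\sqrt q$, and any two vertices are joined by at most $8\ell n\lambda^{2n}$ self-avoiding paths of length $n\geq1$.
\end{proposition}

\begin{proof}
By (D1) and (D3), no nonempty reduced word of length at most $2$ is trivial. So the Cayley graph has degree $2m$.

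Let $w$ and $w'$ be reduced words such that $ww'$ is trivial, of length $L\geq1$. We run Dehn's algorithm on the cyclic word $ww'$, but instead of erasing letters we \emph{match} them in pairs. The unmatched letters form the current cyclic word. There are two moves.
\begin{enumerate}
\item[(i)] If two cyclically consecutive unmatched letters are inverse to each other, match them.
\item[(ii)] If (i) does not apply and some letters are unmatched, find $E$ and $D$ as in (D3) for the current word. Insert the word $E^{-1}D$ immediately after the last letter of $E$, and match the letters of $E$ with those of $E^{-1}$.
\end{enumerate}
Each inserted word is a cyclic permutation of a relator or of its inverse, and so is reduced. Inserting a word of length $s$ shortens the current word by at least $\gamma s$. Hence the process stops after some number $k$ of insertions, whose lengths satisfy
\[
s_1+\dots+s_k\leq L/\gamma\leq3L,\qquad k\leq3L/\ell .
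\]
Only letters that are cyclically consecutive among the unmatched ones are ever matched. So the result is a word $V$ of length at most $4L$, together with a noncrossing perfect matching of its letters in which matched letters are mutually inverse.

Define the \emph{record} to consist of the length of $V$, the matching, and the positions and letters of the $k$ inserted words. It does not include the letters of $ww'$. We bound the number of possible records.

The inserted words are nested like parentheses. Their positions are therefore determined by marking the first letter and the last letter of each. The matching is a Dyck word, and is determined by marking its peaks and valleys. A peak is a pair of adjacent matched letters. Since $w$, $w'$ and the inserted words are reduced, a peak can occur only at the junction of $w$ and $w'$ or at one of the two ends of an inserted word. So there are at most $2k+1$ peaks and at most $2k$ valleys.

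Altogether we place at most $t=18L/\ell+1$ marks, of three kinds, at $4L$ possible positions. The number of ways to do so is at most
\[
\sum_{j\leq t}\binom{12L}{j}\leq(1+1/\ell)^{12L}\ell^{\,t}\leq\ell\exp\{(12+18\log\ell)L/\ell\}.
\]
The marks determine the lengths $s_i$. By (D2), and because $s^{-1}\log(2s)$ decreases for $s\geq2$, the number of choices for the inserted words is at most
\[
\prod_i2s_iq^{\beta s_i}\leq\exp\{3L\log(2\ell)/\ell\}\,q^{\beta L/\gamma}.
\]
Including the choice of the length of $V$, there are at most $4\ell L\lambda^L$ records.

\emph{Cogrowth.} Take $w'$ empty. Fix the record and read $w$ from left to right. A letter is already determined unless it is matched with a later letter of $w$. There are at most $L/2$ such letters. Each has at most $q$ possible values, or $q+1$ if it is the first letter of $w$. So there are at most $8\ell L(\lambda\sqrt q)^L$ trivial reduced words of length $L$. By Grigorchuk's formula (or Kesten's, if there are no relators), $\alpha\leq\lambda\sqrt q$.

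\emph{Self-avoiding paths.} Fix two vertices at distance at most $n$, and let $w'$ label a fixed geodesic from the second to the first. Let $w$ label a self-avoiding path of length $n$ from the first to the second. Then $L\leq2n$.

Suppose that two letters of $w$ were matched. The subword of $V$ that begins and ends with these letters is perfectly matched, so it is freely trivial. It arises from a nonempty subword of $w$ by successive insertions of trivial words. That subword of $w$ is therefore trivial, which contradicts self-avoidance.

So every letter of $w$ is matched with a letter of $w'$ or of an inserted word. The record thus determines $w$, and there are at most $8\ell n\lambda^{2n}$ possibilities.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dehn}}
We may take $\ell=10^4$, for which $\varepsilon(\ell)<0.021$. By Proposition~\ref{prop:count}, we have $\alpha\leq e^{0.021}q^{5/8}$, and the path count in Definition~\ref{def:sparse} holds with $\theta=e^{0.043}q^{1/4}$. Since $q^{1/8}\geq3^{1/8}>e^{0.13}$,
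\[
\alpha\theta\leq e^{0.064}q^{7/8}<q . \qed
\]

\subsection{Sharpness of the threshold}\label{ssec:sharp}
We prove the assertion of Note~\ref{note:sharp}. Let $F$ be the free group on $a_1,\dots,a_m$, and let $K$ be the normal closure of $a_1^\ell$. Put
\[
\Lambda=F/K,\qquad\Gamma=F/[K,K].
\]
By the normal form theorem for free products, $\Lambda$ has a Dehn presentation with parameters $(\ell,0,1)$. So $\Lambda$ is sparse for large $\ell$, and by Proposition~\ref{prop:count} its cogrowth tends to $\sqrt q$ as $\ell\to\infty$. The kernel $A=K/[K,K]$ of $\Gamma\to\Lambda$ is infinite and abelian. Hence the two groups have the same $R$ \cite{kesten}, and the same $\alpha$.

The non-backtracking paths between two vertices have as their generating function an entry of the operator $(1-t^2)\bigl((1+qt^2)I-t\,dP\bigr)^{-1}$. By \eqref{eq:alpha}, this operator is analytic for $|t|<1/\alpha$. So every $\theta>\alpha$ is admissible in the path count for $\Gamma$. For large $\ell$ we can thus arrange that $\alpha\theta<(1+\delta)q$.

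Suppose that the $n^{-3/2}$ law held on $\Gamma$. Then $\eta_\Gamma$ would be of order $(R-r)^{-1/2}$, as $\eta_\Lambda$ is, and Proposition~\ref{prop:ratio} would apply to $\Gamma$. The conformal measure of $\Lambda$ lifts to a conformal measure on the $A$-invariant $R$-harmonic functions on $\Gamma$. By uniqueness, $\varphi=1$ on $A$. Fatou's lemma then gives
\[
\eta_\Lambda(r)/\eta_\Gamma(r)=\sum_{x\in A}\varphi_r(x)\longrightarrow\infty,
\]
which is a contradiction.

\end{document}
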